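\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RO}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Des}{\mathcal{D}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\FD}{\mathfrak{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
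\numberwithin{equation}{section}

\title[Central values and the descent method]{Simultaneous non-vanishing of central values and the descent method for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field, and let $\Pi_1,\ldots,\Pi_m$ be self-dual cuspidal representations of general linear groups over $F$. If they are orthogonal of total degree at most $4r+4$, we prove that there are infinitely many symplectic cuspidal representations $\Sigma$ of $\GL_{2r}$ with $L(\frac12,\Pi_i\times\Sigma)\neq0$ for all $i$. If they are symplectic of total degree at most $4r$, with $r\geq2$, the same holds with $\Sigma$ orthogonal.

In particular, for every $n\geq3$, any two cuspidal representations of $\SO_{n+1}$ with generic parameters have infinitely many common twists on $\SO_n$ with non-zero central values. The main tool is a composition law for successive automorphic descents.
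\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ring of adeles $\BA$, and let $\psi$ be a nontrivial character of $F\backslash\BA$. For an algebraic group $N$ over $F$, put $[N]=N(F)\backslash N(\BA)$. Cuspidal representations are irreducible and are realized on smooth cusp forms.

A self-dual cuspidal representation $\Pi$ of $\GL_d(\BA)$ is \emph{orthogonal} or \emph{symplectic} according as its symmetric square or its exterior square $L$-function has a pole at $s=1$. We call $d$ its degree. We write $L(s,\Pi\times\Sigma)$ for the complete Rankin--Selberg $L$-function.

\subsection{Non-vanishing of twists}

Given $\Pi$, one expects that $L(\frac12,\Pi\times\Sigma)\neq0$ for many $\Sigma$ in any natural family, unless root numbers prevent it. The problem becomes harder as the degree of $\Sigma$ decreases. For twists by characters, it was solved in degree two by Waldspurger and Friedberg--Hoffstein \cite{Wa91,FH95} with quadratic characters, and in degrees three and four by Luo and Radziwi{\l}{\l}--Yang \cite{Luo05,RY} with Dirichlet characters. Blomer--Li--Miller \cite{BLM19} treated self-dual forms on $\GL_4$ twisted by $\GL_2$.

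In arbitrary rank, results are known when the two groups are adjacent. W.~Zhang \cite{Zh14} proved non-vanishing for $\mathrm U_{n+1}\times\mathrm U_n$, using the Burger--Sarnak principle in the form given by Prasad \cite{Pr07}. Nelson--Venkatesh \cite{NV21} evaluated the first moment for $\SO_{n+1}\times\SO_n$ under local hypotheses. Ginzburg--Jiang--Rallis and Jiang--Zhang \cite{GJR04,JZ20a,JZ20b} showed that a non-zero descent to a smaller group gives a non-zero central value. The difficulty in using this is to prove that a descent of large corank has a non-zero cuspidal part.

We study the simultaneous problem: given \emph{two} cuspidal representations $\pi_1,\pi_2$ of $\SO_{n+1}$, is there a cuspidal representation $\tau$ of $\SO_n$ with
\[
 L(\tfrac12,\pi_1\times\tau)\,L(\tfrac12,\pi_2\times\tau)\neq0\,?
\]
For $n=2$, Saha--Schmidt \cite{SS13} obtained such twists of holomorphic newforms from the Fourier coefficients of Yoshida lifts. Jana--Nunes \cite{JN} proved a related result for general linear groups, in which the twist is on $\GL_n$ and the fixed forms are on $\GL_{n+1}$ and $\GL_{n-1}$. To our knowledge, the question above has been open beyond low rank. We answer it for every $n\geq3$.

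\subsection{Main results}

We consider two cases.
\begin{itemize}
\item[(O)] The fixed representations are orthogonal, the twist is symplectic, $r\geq1$, and $d(r)=4r+4$.
\item[(S)] The fixed representations are symplectic, the twist is orthogonal, $r\geq2$, and $d(r)=4r$.
\end{itemize}

\begin{thm}\label{main1}
In either case, let $\Pi_1,\ldots,\Pi_m$ be cuspidal representations of the indicated type, of total degree at most $d(r)$. There are infinitely many cuspidal representations $\Sigma$ of $\GL_{2r}(\BA)$ of the opposite type such that
\[
 L(\tfrac12,\Pi_i\times\Sigma)\neq0\qquad(1\leq i\leq m).
\]
More precisely, let $v$ be a finite place at which all $\Pi_i$ are unramified and the product of their central characters is trivial. Then $\Sigma_v$ may be prescribed to be any self-dual supercuspidal representation of the opposite type.
\end{thm}

\begin{cor}\label{main2}
Let $n\geq3$, and let $\pi_1,\pi_2$ be cuspidal representations, with generic Arthur parameters, of quasi-split special orthogonal groups in $n+1$ variables. There are infinitely many cuspidal representations $\tau$ of quasi-split special orthogonal groups in $n$ variables, with distinct cuspidal lifts to the general linear group, such that
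\[
 L(\tfrac12,\pi_1\times\tau)\,L(\tfrac12,\pi_2\times\tau)\neq0 .
\]
\end{cor}

For even $n$, the discriminant of the group carrying $\tau$ is allowed to vary, as in \cite{SS13}.

\begin{exmp}
Take $r=1$ in case \textup{(O)}. Every orthogonal cuspidal representation of $\GL_d(\BA)$ with $d\leq8$ has infinitely many twists by cusp forms on $\PGL_2$ with non-zero central value.
\end{exmp}

\subsection{Ideas of the proof}

As in \cite{SS13}, we first assemble the $\Pi_i$ into one cuspidal representation $\pi$ of a larger group $\SO(V)$. We must then show that a Bessel descent of $\pi$ to about half the dimension of $V$ contains a cusp form.

The starting point is Z.~Wang's composition law for finite symplectic groups \cite[Theorem 1.2 and Section 5.2]{Wang}, which builds on the root exchanges of \cite{GRS03,GRS11}. Wang composes two descents in increasing order, with indexes $(2\ell,2\ell+2)$. After all possible root exchanges, one variable remains, and he takes the Fourier expansion in it. Its terms are indexed by vectors in a quadratic plane. The anisotropic vectors give compositions with indexes $(2\ell+2,2\ell)$, which vanish under his hypothesis.

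We use the same expansion but keep the anisotropic terms. The isotropic terms are removed by the choice of a vector at $v$. For orthogonal groups this gives a passage
\[
 (p,p')\longrightarrow(p+2,p'-2)
\]
between odd indexes whenever $p<p'$, and we iterate it from $p=1$ until the indexes have crossed.

Non-vanishing alone does not survive this passage, since it could come from the isotropic terms. We propagate a stronger property: the global Fourier coefficient detects every non-zero vector of the corresponding twisted Jacquet module at $v$. For $p=1$, we prove this by restricting to a subgroup of corank one, with local vectors chosen so that every cuspidal constituent is globally generic. After the last passage, we apply the property to a supercuspidal vector.

\subsection{Remarks on the hypotheses}

The bound $d(r)$ is the point at which the iteration stops, and we prove nothing for larger degree. We do not control the conductor or the archimedean components of $\Sigma$. We use Arthur's classification for quasi-split orthogonal groups, so our results have the same standing as that classification. See \cite{AGIKMS} for its dependence on the twisted weighted fundamental lemma.

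\subsection{Organization of this paper}

Section~\ref{sec2} states the results quoted from the literature. Section~\ref{sec3} studies the kernel of a Fourier coefficient at one place. Sections~\ref{sec4} and~\ref{sec5} prove the two main inputs, namely the composition law and the case of corank one. The main theorems are proved in Section~\ref{sec6}.

\section{Classification and descents of representations of orthogonal groups}\label{sec2}

\subsection{Parameters and generic representations}

Let $k$ be a local field of characteristic zero, and let $W$ be a quadratic space over $k$ with $\SO(W)$ quasi-split. A parameter of $\SO(W)$ is a representation of the Weil--Deligne group of dimension $2\lfloor\dim W/2\rfloor$. It is symplectic if $\dim W$ is odd. It is orthogonal, with determinant given by the discriminant of $W$, if $\dim W$ is even. In the latter case, members of packets are counted up to $\RO(W)$-conjugacy. This does not affect genericity, since each Whittaker datum is fixed by a reflection. A parameter is \emph{generic} if its packet has a generic member.

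For a parameter $N$, let $A_N$ be its component group. For $\eta\in A_N$, let $N^\eta$ be the $(-1)$-eigenspace of an involution representing $\eta$. We use the following results.

\begin{itemize}
\item[(F1)] \cite{Ar13,At17,Ka13,CS80} A generic packet has exactly one generic member for each Whittaker datum. Proper similitudes of $W$ preserve the packet and permute the Whittaker data transitively. If $\dim W$ is even, a similitude with multiplier $c$ twists the character of $A_N$ by $\eta\mapsto\det N^\eta(c)$. If $W$ and the datum are unramified, a spherical representation with generic parameter is generic.

\item[(F2)] \cite{Xu17,AG17} Suppose that $k$ is $p$-adic and that the parameter is a sum of distinct irreducible self-dual representations of the Weil group, each of the same type as the parameter. Then all members of its packet are supercuspidal. If $W$ and all the summands have even dimension, no member is fixed by $\RO(W)$.
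\end{itemize}

Now let $W$ be defined over $F$. A cuspidal representation $\sigma$ of the quasi-split group $\SO(W)$ has an Arthur parameter, determined by its near equivalence class. This parameter is \emph{generic} if it is an isobaric sum of distinct self-dual cuspidal representations. We then call it the \emph{lift} of $\sigma$.

\begin{itemize}
\item[(F3)] \cite{GRS11}, \cite[Proposition 8.3.2]{Ar13} For any Whittaker datum, every isobaric sum of distinct cuspidal representations of the appropriate type, total degree and central character is the lift of a globally generic cuspidal representation.

\item[(F4)] \cite[Theorem 1.5.2]{Ar13}, \cite{MW12} If $\sigma$ has generic parameter, then each $\sigma_w$ lies in the packet of the local parameter of its lift, and this packet is generic. The number of irreducible summands of the cuspidal spectrum that have this lift and are everywhere locally $\RO(W)$-conjugate to $\sigma$ is one if $\dim W$ is odd, and at most two if $\dim W$ is even.

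\item[(F5)] \cite{Moe09} The members of a $p$-adic Arthur packet have the same infinitesimal parameter. Hence, if one component $\sigma_u$ has a parameter as in (F2), then the Arthur parameter of $\sigma$ is generic. If the parameter of $\sigma_u$ is moreover irreducible, then the lift is cuspidal.
\end{itemize}

The Weil group of a $p$-adic field has infinitely many irreducible representations of dimension $2r$ of each type. Indeed, let $L$ be the unramified extension of degree $2r$, and let $L_0$ be its subfield of index two. One induces regular characters of $L^\times$ whose restriction to $L_0^\times$ is trivial, or is the character of $L/L_0$.

\subsection{Bessel descents}

A \emph{Bessel pair} $(V,W)$ is given by a decomposition
\[
 V=(X\oplus X^*)\perp\langle a\rangle\perp W,
\]
where $X,X^*$ are totally isotropic and $a$ is anisotropic. We assume that $\SO(V)$ and $\SO(W)$ are quasi-split. Choose a basis $a_1,\ldots,a_s$ of $X$, and put $a_{s+1}=a$. Let $N_B$ be the unipotent radical of the stabilizer of the flag defined by this basis. Define
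\[
 \psi_B(\exp Z)=\psi\Bigl(\sum_{i=1}^s\text{coefficient of $a_i$ in }Za_{i+1}\Bigr).
\]
The local descent $\Des(\pi)$ is the $\SO(W)$-module of $(N_B,\psi_B)$-coinvariants of $\pi$. For $s=0$ it is the restriction of $\pi$, and this is the only case we use over $\BR$. The global descent of a cusp form $\varphi$ is the function
\[
 \Des(\varphi)(h)=\int_{[N_B]}\varphi(nh)\psi_B(n)^{-1}\,dn,
 \qquad h\in[\SO(W)].
\]

\begin{itemize}
\item[(F6)] (The local Gan--Gross--Prasad conjecture \cite{GGP12}, proved in \cite{MW12} over $p$-adic fields and in \cite{CL,Ch} over $\BR$.) Let $M$ and $N$ be generic parameters of the odd and the even group of the pair. Among the relevant pure inner forms, exactly one pair $(\pi,\sigma)$ with these parameters satisfies $\Hom(\Des(\pi),\sigma)\neq0$. Relative to Whittaker data $\fw_V,\fw_W$ determined by $(V,W)$, it corresponds to the character
\[
 \chi(\xi,\eta)=\epsilon(M^\xi\otimes N)\,\epsilon(M\otimes N^\eta)\,
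 \det N(-1)^{\frac{\dim M^\xi}2}\det N^\eta(-1)^{\frac{\dim M}2}
\]
of $A_M\times A_N$.

\item[(F7)] \cite[Theorem 5.7]{JZ20a} Let $\pi$ and $\tau$ be cuspidal representations of $\SO(V)$ and $\SO(W)$ with generic parameters. If $\Des(\varphi)$ is not orthogonal to $\tau$ for some $\varphi\in\pi$, then $L(\frac12,\pi\times\tau)\neq0$.
\end{itemize}

The condition in (F6) is unchanged by outer conjugation on the even group, and by passage to contragredients.

\begin{lem}\label{local}
Let $(V,W)$ be a Bessel pair over $k$, let $\pi$ be an irreducible generic representation of $\SO(V)$, and let $\phi$ be a generic parameter of $\SO(W)$. Assume one of the following.
\begin{enumerate}
\item[(a)] The field $k$ is $p$-adic, $\SO(V)$ is split, and the parameter of $\pi$ is unramified.
\item[(b)] The field $k$ is $\BR$, and $\phi=\rho\oplus\rho^\vee$, where $\rho$ is a sum of characters $|\cdot|^{it_j}$ with $t_j\in\BR^\times$.
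\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(i)] Under \textup{(a)}, every irreducible quotient of $\Des(\pi)$ with parameter $\phi$ is $\fw_W$-generic.
\item[(ii)] There is a proper similitude $g$ of $V$ such that the $\fw_W$-generic member of the packet of $\phi$ is a quotient of $\Des(\pi^g)$. If $\dim V$ is odd, we may take $g=1$. Under \textup{(b)}, we may take $g$ independent of $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
One of $M,N$ has the form $\rho\oplus\rho^\vee$, with $\rho$ a sum of characters. Suppose that it is $M$. Then $A_M$ is trivial. Since $\dim N^\eta$ is even,
\[
 \epsilon(M\otimes N^\eta)=\det(\rho\otimes N^\eta)(-1)=\det N^\eta(-1)^{\dim\rho}.
\]
Thus $\chi=1$, and the pair singled out by (F6) is the generic pair for $(\fw_V,\fw_W)$.

Suppose that it is $N$. Then $\det N=1$ and $\epsilon(M^\xi\otimes N)=\det(M^\xi\otimes\rho)(-1)=1$. Thus $\chi$ is trivial on $A_M$. The pair therefore lives on $(V,W)$, and its member on the odd group is generic. Under (b), the group $A_N$ is trivial. Under (a), either $A_N$ is trivial, or it has order two and $\det N^\eta$ is the unramified quadratic character for $\eta\neq1$. By (F1), the member on the even group is then generic for some Whittaker datum.

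This proves (i). In all cases the member on $\SO(V)$ is generic for some datum, and under (b) this datum is $\fw_V$. Part (ii) now follows from (F1).
\end{proof}

\section{Fourier coefficients and their kernels}\label{sec3}

Fix a cuspidal representation $\pi$ of $G=\SO(V)$ and a finite place $v$, and write $\pi=\pi_v\otimes\pi^v$.

Let $\fn$ be the Lie algebra of a unipotent $F$-subgroup $N$ of $G$, and let $\lambda$ be a linear form on $\fn$ that vanishes on $[\fn,\fn]$. Put $\psi_\lambda(\exp Z)=\psi(\lambda(Z))$ and
\[
 \CP_{\fn,\lambda}(\varphi)=\int_{[N]}\varphi(n)\psi_\lambda(n)^{-1}\,dn .
\]
Let $J(\fn,\lambda)$ be the space of $(N(F_v),\psi_\lambda)$-coinvariants of $\pi_v$, and let $[x]$ denote the class of $x\in\pi_v$. This space makes sense also when $\fn$ and $\lambda$ are only defined over $F_v$.

\begin{defn}
The kernel of $\CP_{\fn,\lambda}$ at $v$ is
\[
 K(\fn,\lambda)=\{[x]\in J(\fn,\lambda)\mid
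 \CP_{\fn,\lambda}(x\otimes x^v)=0\text{ for all }x^v\in\pi^v\}.
\]
\end{defn}

For $\gamma\in G(F)$, left invariance of cusp forms gives
\begin{equation}\label{conj}
 \pi_v(\gamma)K(\fn,\lambda)=K\bigl(\mathrm{Ad}(\gamma)\fn,\ \lambda\circ\mathrm{Ad}(\gamma)^{-1}\bigr).
\end{equation}
If $A$ is a unipotent $F$-group normalizing $(\fn,\lambda)$, it follows that $K(\fn,\lambda)$ is stable under $A(F_v)$. Indeed, $A(F)$ is dense in $A(F_v)$ and $\pi_v$ is smooth.

\subsection{Fourier expansion}

\begin{lem}\label{fourier}
Let $(\fd,\lambda)$ be as above, and let $\fc\subset\fd$ be an $F$-subspace containing $[\fd,\fd]$. Let $\Xi$ be the affine space of linear forms on $\fd$ that agree with $\lambda$ on $\fc$.
\begin{enumerate}
\item[(i)] For $\xi\in\Xi(F)$, the image of $K(\fc,\lambda)$ in $J(\fd,\xi)$ lies in $K(\fd,\xi)$.
\item[(ii)] Let $\xi_0\in\Xi(F_v)$ and $x\in\pi_v$. Suppose that $[x]\in K(\fd,\xi)$ for all $\xi\in\Xi(F)$ sufficiently close to $\xi_0$. Then the class of $x$ in $J(\fd,\xi_0)$ lies in the image of $K(\fc,\lambda)$.
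\end{enumerate}
\end{lem}

\begin{proof}
Put $D=\exp\fd$. The functional $\CP_{\fd,\xi}$ is an integral of $D(\BA)$-translates of $\CP_{\fc,\lambda}$, and $K(\fc,\lambda)$ is $D(F_v)$-stable. This proves (i).

For (ii), take a lattice $\Lambda$ in a complement of $\fc(F_v)$ in $\fd(F_v)$, and put
\[
 x'=\mathrm{vol}(\Lambda)^{-1}\int_\Lambda\psi_v(-\xi_0(Z))\,\pi_v(\exp Z)x\,dZ .
\]
In $J(\fd,\xi)$ we have $[x']=[x]$ if $\psi_v\circ(\xi-\xi_0)$ is trivial on $\Lambda$, and $[x']=0$ otherwise. For large $\Lambda$, therefore, $[x']\in K(\fd,\xi)$ for every $\xi\in\Xi(F)$. The Fourier expansion
\[
 \CP_{\fc,\lambda}=\sum_{\xi\in\Xi(F)}\CP_{\fd,\xi}
\]
shows that $[x']\in K(\fc,\lambda)$. Finally, $[x']=[x]$ in $J(\fd,\xi_0)$.
\end{proof}

\subsection{Exchanging Roots Lemma}

We need the root exchange of \cite[Section 7.1]{GRS11} in a form that keeps track of kernels.

\begin{lem}\label{exchange}
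Let $\fa=\fc\oplus\fx\oplus\fy$ be the Lie algebra of a unipotent $F$-subgroup $A$, with $[\fa,\fa]\subset\fc$. Let $\lambda\in\fa^*$ vanish on $[\fa,\fc]$, $[\fx,\fx]$ and $[\fy,\fy]$, and suppose that $\lambda([\cdot,\cdot])$ is a perfect pairing on $\fx\times\fy$. There is an isomorphism
\[
 J(\fc+\fx,\lambda)\xrightarrow{\ \sim\ }J(\fc+\fy,\lambda),
\]
determined up to a scalar by the data over $F_v$, which maps $K(\fc+\fx,\lambda)$ onto $K(\fc+\fy,\lambda)$.
\end{lem}

\begin{proof}
The group $A(F_v)$ acts on $J(\fc,\lambda)$ through a Heisenberg group. By the Stone--von Neumann theorem, $J(\fc,\lambda)=\omega\otimes E$, where $\omega$ is the Schr\"odinger representation and $A(F_v)$ acts trivially on $E$. The coinvariants of $\omega$ for either Lagrangian are one-dimensional. Thus both spaces in the statement are identified with $E$, up to a scalar.

Since $K(\fc,\lambda)$ is $A(F_v)$-stable, it equals $\omega\otimes E_0$ for a subspace $E_0\subset E$. By symmetry, it is enough to show that $K(\fc+\fx,\lambda)$ is the image of $K(\fc,\lambda)$.

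One inclusion is Lemma~\ref{fourier}(i). Conversely, let $[x]\in K(\fc+\fx,\lambda)$. Every rational extension $\xi$ of $\lambda|_\fc$ to $\fc+\fx$ is the conjugate of $\lambda$ by $\exp Z$ for a unique $Z\in\fy(F)$. If $\xi$ is close to $\lambda$ at $v$, then $Z$ is small at $v$, and $\exp Z$ fixes $x$. By \eqref{conj}, $[x]\in K(\fc+\fx,\xi)$. Now apply Lemma~\ref{fourier}(ii).
\end{proof}

\section{Composition Law}\label{sec4}

Keep $\pi$ and $v$, and fix a totally isotropic subspace $I\subset V$ of dimension $n\geq3$. Let $R\subset G$ be the subgroup that preserves $I$ and acts trivially on $I^\perp/I$. Its Lie algebra is
\[
 \fr=\{Z\in\mathfrak{so}(V)\mid ZI^\perp\subset I\}.
\]
Restriction to $I^\perp$ is a surjective homomorphism of Lie algebras $\fr\to\Hom(I^\perp,I)$. All subalgebras below contain its kernel, and all linear forms vanish on that kernel. We may therefore compute in $\Hom(I^\perp,I)$.

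\begin{defn}
A \emph{chain datum} $\FD$ of type $(s,t)$, where $s+t=n$ and $t\geq1$, consists of a basis $a_1,\ldots,a_s,b_1,\ldots,b_t$ of $I$, a complement $U$ of $I$ in $I^\perp$, and two orthogonal anisotropic vectors $a=a_{s+1}$ and $b=b_{t+1}$ in $U$.
\end{defn}

Put $U^a=U\cap a^\perp$. Define $f\colon I\to I^\perp$ and $\lambda\in\fr^*$ by
\[
 fa_i=a_{i+1},\qquad fb_l=b_{l+1},\qquad\lambda(Z)=\tr_I(Z\circ f).
\]
For $d\in\frac12\BZ$, give $a_i$ the height $i$ for $i\leq s+1$, give $b_l$ the height $l+d$ for $l\leq t$, and give $U^a$ infinite height. Let $\fn_d=\fn_d(\FD)$ consist of the elements of $\fr$ that strictly lower the resulting filtration of $I^\perp$. For basis vectors $p,q$ of finite height, with $p\in I$, we write $[q\to p]$ for the map that sends $q$ to $p$ and kills $U^a$ and the other basis vectors.

Suppose that $d\geq s-t$. Then $b_t$ has maximal height in $I$, so $b_t$ does not occur in $ZZ'b$ for $Z,Z'\in\fn_d$. On the other basis vectors of $I$, the map $f$ raises the height by one. Hence
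\begin{equation}\label{height}
\parbox{0.82\textwidth}{$\lambda(ZZ')$ involves only those components of $Z,Z'\in\fn_d$ that together lower the height by exactly one.}
\end{equation}
In particular, $\lambda$ vanishes on $[\fn_d,\fn_d]$ when $d\geq s-t$ is an integer. Put
\[
 J(\FD)=J(\fn_s,\lambda),\qquad K(\FD)=K(\fn_s,\lambda).
\]

To interpret these spaces, choose a totally isotropic subspace dual to $I$ and orthogonal to $U$. The vectors $a_i$ define a Bessel pair $(V,W_\FD)$, in which $W_\FD$ is spanned by $U^a$, the vectors $b_1,\ldots,b_t$ and their duals. We assume that $\dim U\leq3$. Then $\exp\fn_s$ is the product of $N_B$ and a maximal unipotent subgroup of $\SO(W_\FD)$, and $\psi_\lambda$ is the product of $\psi_B$ and a generic character. Thus
\begin{equation}\label{meaning}
 J(\FD)=\Wh(\Des(\pi_v)),
\end{equation}
where $\Wh$ denotes Whittaker coinvariants. Likewise, $\CP_{\fn_s,\lambda}(\varphi)$ is the Whittaker coefficient of $\Des(\varphi)$. This is the composition of descents with indexes $(2s+1,2t+1)$.

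A \emph{rescaling} of $\FD$ multiplies all the $a_i$ by one scalar and all the $b_l$ by another. It changes neither $\fn_d$ nor $\lambda$.

Assume now that $s<t$. For a scalar $y$, we define a chain datum $\FD_y$ of type $(s+1,t-1)$. Its first chain is
\[
 a'_1=b_1,\qquad a'_{i+1}=b_{i+1}+ya_i\quad(1\leq i\leq s+1).
\]
If $t\geq s+2$, we require $y\neq0$ and put
\[
 b'_l=b_{l+1}\quad(1\leq l\leq t),\qquad U'=\langle a'_{s+2}\rangle\oplus U^a .
\]
If $t=s+1$, we require $a'_{s+2}=b+ya$ to be anisotropic and put
\[
 b'_l=y(a,a)\,b_{l+1}-(b,b)\,a_l\quad(1\leq l\leq t),\qquad U'=U .
\]
In the second case, the change of basis on each plane $\langle a_l,b_{l+1}\rangle$ has determinant $\pm(b+ya,b+ya)\neq0$, and $b'_t$ is orthogonal to $b+ya$.

\begin{thm}[Composition Law]\label{law}
Let $\FD$ be a chain datum over $F$ of type $(s,t)$, with $s<t$ and $K(\FD)=0$.
\begin{enumerate}
\item[(i)] If $t\geq s+2$, then $K(\FD_1)=0$.
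\item[(ii)] Suppose that $t=s+1$. Let $y_0\in F_v$ with $b+y_0a$ anisotropic, and let $0\neq z\in J(\FD_{y_0})$. There are $y\in F$ and $\gamma\in G(F_v)$ such that $\gamma$ carries $\FD_{y_0}$ to a rescaling of $\FD_y$, and
\[
 \gamma z\notin K(\FD_y).
\]
\end{enumerate}
\end{thm}

The proof uses the following lemma.

\begin{lem}\label{slide}
Let $\FD$ be any chain datum of type $(s,t)$, and let $d$ be an integer with $\max(0,s-t)\leq d\leq s$. There is an isomorphism $J(\fn_d,\lambda)\simeq J(\FD)$, determined up to a scalar by the data over $F_v$. If $\FD$ is defined over $F$, it maps $K(\fn_d,\lambda)$ onto $K(\FD)$.
\end{lem}

\begin{proof}
We compare $\fn_d$ with $\fn_{d-1}$ when $0\leq d\leq s$ and $d-1\geq s-t$. Put $\fc=\fn_d\cap\fn_{d-1}$ and
\[
 X_l=[b_l\to a_{l+d-1}],\qquad Y_l=[a_{l+d}\to b_l],\qquad 1\leq l\leq s+1-d,
\]
omitting $X_1$ if $d=0$. Lift these elements to $\fr$, and let $\fx$ and $\fy$ be their respective spans. Then
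\[
 \fn_d=\fc\oplus\fx,\qquad\fn_{d-1}=\fc\oplus\fy,\qquad\fn_{d-1/2}=\fc\oplus\fx\oplus\fy .
\]
For the heights attached to $d-\frac12$, the elements $X_l$ and $Y_l$ lower the height by $\frac12$, and $\fc$ consists of the elements that lower it by at least one. Hence $[\fn_{d-1/2},\fn_{d-1/2}]\subset\fc$. By \eqref{height}, $\lambda$ vanishes on $[\fn_{d-1/2},\fc]$. It vanishes on $[\fx,\fx]$ and $[\fy,\fy]$, since it is a character of $\fn_d$ and of $\fn_{d-1}$.

The only non-zero products of an $X$ and a $Y$ are
\[
 X_lY_l=[a_{l+d}\to a_{l+d-1}],\qquad Y_{l-1}X_l=[b_l\to b_{l-1}].
\]
Therefore
\begin{equation}\label{pairing}
 \lambda([X_l,Y_{l'}])=\delta_{l,l'}-\delta_{l,l'+1}.
\end{equation}
If $d\geq1$, this pairing is perfect, and Lemma~\ref{exchange} applies. Composing the resulting isomorphisms proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{law}]
\emph{Step 1: Exchange all but one variable.}
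By Lemma~\ref{slide}, $K(\fn_0,\lambda)=0$. Take $d=0$ in the proof of that lemma, which is allowed because $s<t$. By \eqref{pairing}, the elements $X_2,\ldots,X_{s+1}$ are perfectly paired with $Y_2,\ldots,Y_{s+1}$. Put
\[
 \fc'=\fc+\langle Y_2,\ldots,Y_{s+1}\rangle .
\]
Lemma~\ref{exchange} gives
\begin{equation}\label{zero}
 K(\fc',\lambda)=0 .
\end{equation}

\emph{Step 2: Identify the Fourier terms.}
The subspace $\fc'$ contains $[\fn_{-1},\fn_{-1}]$, and $\fn_{-1}=\fc'\oplus\langle Y_1\rangle$ with $Y_1=[a_1\to b_1]$. The extensions of $\lambda|_{\fc'}$ to $\fn_{-1}$ are thus the forms
\[
 \lambda_y(Z)=\tr_I(Z\circ f_y),
\]
where $f_yb_1=b_2+ya_1$ and $f_y=f$ on the other basis vectors. By construction,
\[
 f_ya'_i=a'_{i+1},\qquad f_yb'_l=b'_{l+1}.
\]
So $\lambda_y$ is the linear form attached to $\FD_y$.

Compare the heights for $(\FD,-1)$ with those for $(\FD_y,1)$. In both filtrations, the first step is the line $\langle b_1\rangle$, and the following steps add the planes
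\[
 \langle a_i,b_{i+1}\rangle=\langle a'_{i+1},b'_i\rangle\qquad(1\leq i\leq s).
\]
If $t\geq s+2$, this continues with $i=s+1$, and then with the lines $\langle b_l\rangle$ for $s+2<l\leq t$. If $t=s+1$, the space $I$ is already exhausted, and both algebras contain $\Hom(U,I)$. In either case,
\[
 \fn_{-1}(\FD)=\fn_1(\FD_y).
\]
Lemma~\ref{slide}, applied to $\FD_y$ with $d=1$, gives isomorphisms
\[
 \iota_y\colon J(\fn_{-1},\lambda_y)\xrightarrow{\ \sim\ }J(\FD_y),
\]
which match the kernels when $y\in F$.

\emph{Step 3: Prove \textup{(i)}.}
Divide the first chain of $\FD_y$ by $y$. Its last vector is then congruent to $a$ modulo $I$. Hence there is $\gamma_y\in R$ carrying $\FD_1$ to this rescaling of $\FD_y$. We may choose $y\mapsto\gamma_y$ to be a morphism over $F$, defined for $y\neq0$, with $\gamma_1=1$.

Let $[x]\in K(\fn_{-1},\lambda_1)$. For $y\in F$ close to $1$ at $v$, the element $\gamma_y$ fixes $x$. By \eqref{conj}, $[x]\in K(\fn_{-1},\lambda_y)$. Lemma~\ref{fourier}(ii) and \eqref{zero} now give $[x]=0$ in $J(\fn_{-1},\lambda_1)$. Thus $K(\FD_1)=0$.

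\emph{Step 4: Prove \textup{(ii)}.}
For $y\in F_v$ close to $y_0$, a rotation of the plane $\langle a,b\rangle$ close to the identity carries the line of $b+y_0a$ to the line of $b+ya$. It also matches their orthogonal lines. Combining it with the change of basis on $I$, we obtain $\gamma_y\in G(F_v)$ carrying $\FD_{y_0}$ to a rescaling of $\FD_y$, with $\gamma_y\to1$ as $y\to y_0$.

Choose $x\in\pi_v$ with $\iota_{y_0}[x]=z$. Since $z\neq0$, Lemma~\ref{fourier}(ii) and \eqref{zero} show that there are $y\in F$, arbitrarily close to $y_0$, with $[x]\notin K(\fn_{-1},\lambda_y)$. Take such a $y$ for which $\gamma_y$ fixes $x$. The isomorphisms $\iota_y$ are determined up to scalars by the data over $F_v$, so $\iota_y[x]$ is a non-zero multiple of $\gamma_yz$. Hence $\gamma_yz\notin K(\FD_y)$.
\end{proof}

\section{Descents of corank one}\label{sec5}

From now on, $V=(I\oplus I^*)\perp V_0$, where
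\[
 (n,\dim V_0)=
 \begin{cases}(2r+1,\,2)&\text{in case (O)},\\(2r-1,\,3)&\text{in case (S)}.\end{cases}
\]
In case (S), the space $V_0$ has an orthogonal basis $a,b,b_*$ with $(b,b)=1$ and $(a,a)=(b_*,b_*)=-1$. Thus $G$ is quasi-split, and its parameters have dimension $d(r)$. We assume that $\pi$ is globally generic.

\begin{thm}\label{start}
There is a chain datum $\FD$ over $F$ of type $(0,n)$, with $U=V_0$, such that $K(\FD)=0$. In case \textup{(S)}, its vectors $a,b$ are those just fixed.
\end{thm}

For such a datum, put $W=a^\perp\subset V$ and $H=\SO(W)$. The group $H$ is split and semisimple. The group $N_H=\exp\fn_0$ is a maximal unipotent subgroup of $H$, and $\psi_H=\psi_\lambda$ is a generic character of it. In this section, genericity on $H$ and the functor $\Wh$ refer to $\psi_H$. We write $H_w=H(F_w)$.

\subsection{The choice of $a$}

Call a finite place \emph{good} if $G$ is split there, $\pi$ is unramified there, and $-1$ and $2$ are squares there. There are infinitely many good places. At a good place, the datum $\fw_W$ of (F6) is $\psi_H$. In case (O), this is because $H$ has only one Whittaker datum. In case (S), both data correspond to the trivial square class, since $(b,b)$, $(a,a)$ and the discriminant of $V$ are squares.

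Fix a good place $u\neq v$. Choose a parameter of $H_u$ as in (F2), all of whose summands have dimension two. In case (S), we take $2r$ summands induced from the unramified quadratic extension, so that the determinant is trivial. Let $\sigma_u$ be a generic member of its packet. It is supercuspidal.

We choose $a$ so that the following conditions hold:
\begin{itemize}
\item[(C1)] $\sigma_u$ is a quotient of $\pi_u|_{H_u}$;
\item[(C2)] at every real place $w$, each principal series with a parameter as in Lemma~\ref{local}(b) is a quotient of $\pi_w|_{H_w}$.
\end{itemize}
In case (S), these follow from Lemma~\ref{local}(ii). In case (O), a proper similitude of $V$ may be multiplied by an element of $G$ so that it preserves $I$, $I^*$ and $V_0$. Conjugating $\pi$ by it amounts to changing $a$. Thus Lemma~\ref{local}(ii) gives, at $u$ and at each real place, a nonempty open set of suitable vectors $a$. We choose $a\in V_0(F)$ by weak approximation, and take any non-zero $b\in V_0$ orthogonal to it. Any basis of $I$ completes the datum $\FD$.

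\begin{lem}\label{global}
Let $\sigma$ be a cuspidal representation of $H$ whose component at $u$ is $\sigma_u$. Then $\sigma$ has generic parameter. If all its local components are generic, then $\sigma$ is globally generic. No two distinct globally generic $\sigma$ with this component at $u$ are nearly equivalent.
\end{lem}

\begin{proof}
The first assertion is (F5). By (F3), there is a globally generic $\sigma^0$ with the same lift. If $\sigma$ is locally generic everywhere, then (F1) shows that it is everywhere locally $\RO(W)$-conjugate to $\sigma^0$. In case (O), we get $\sigma=\sigma^0$ from (F4).

In case (S), let $c$ be the reflection in $b_*$. It fixes $(N_H,\psi_H)$, so $(\sigma^0)^c$ is also globally generic. By (F2), the representations $\sigma^0$ and $(\sigma^0)^c$ have non-isomorphic components at $u$. By (F4), $\sigma$ is one of them, and its component at $u$ determines which. Since the lift depends only on the near equivalence class, the last assertion follows.
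\end{proof}

\subsection{Vectors that force genericity}

\begin{lem}\label{finite}
Let $w$ be a finite place. Then $\Wh(\pi_w|_{H_w})\neq0$. If $x\in\pi_w$ has non-zero class in this space, there is a non-zero $x'\in\pi_w$ with the following property: for every $H_w$-map $B$ from $\pi_w$ to a smooth representation $E$,
\[
 Bx'\neq0\quad\Longrightarrow\quad[Bx]\neq0\text{ in }\Wh(E).
\]
\end{lem}

\begin{proof}
The generic characters of $G(F_w)$ are obtained by continuing the chain $b_1,\ldots,b_n$ with a vector $e\in V_0(F_w)$. In case (O), the vector $e$ is anisotropic, and only the square class of $(e,e)$ matters. We may thus take $e=b+ya$ for some $y$. In case (S), there is one Whittaker datum, and we may continue the chain with the isotropic vector $e=b+a$, followed by $b_*$. In both cases the character restricts to $\psi_H$ on $N_H$. As $\pi_w$ is generic, the first assertion follows.

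The functor $\Wh$ is the tensor product, over the Hecke algebra of $H_w$, with a Gelfand--Graev module. Each Bernstein component of this module is finitely generated \cite{BH03}. It is flat because $\Wh$ is exact, and hence projective because the category is Noetherian. So, on each Bernstein component, $\Wh$ is a direct summand of a functor $E\mapsto(E^{K_0})^{\oplus j}$, with $K_0$ a compact open subgroup.

Choose a Bernstein component in which $[x]$ has non-zero projection. We obtain a natural transformation $\alpha_E\colon\Wh(E)\to E$ of functors to vector spaces, with $\alpha_{\pi_w}[x]\neq0$. Put $x'=\alpha_{\pi_w}[x]$. Then $Bx'=\alpha_E[Bx]$, which proves the lemma.
\end{proof}

\begin{lem}\label{real}
Let $w$ be a real place. There is a non-zero $x_w\in\pi_w$ such that, if $\sigma_w$ is irreducible with generic parameter and some continuous $H_w$-map $\pi_w\to\sigma_w$ does not kill $x_w$, then $\sigma_w$ is generic.
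\end{lem}

\begin{proof}
Choose maximal compact subgroups $K_H\subset K_G$. The $K_G$-finite vectors are dense in $\pi_w$ and have a countable basis. By (C2), some basis vector $x_0$ has non-zero image in the principal series for a set of parameters $(t_j)$ that is not a null set. Consequently, no non-zero element of the center of the enveloping algebra of $H_w$ kills $x_0$.

The irreducible self-dual representations of the Weil group of $\BR$ are $1$, $\mathrm{sgn}$, and the two-dimensional representations $I_l$ with $l\geq1$. They contribute the coordinates $0$ and $\pm l/2$ to the infinitesimal character. A given type of a maximal compact subgroup occurs in only finitely many discrete series, up to central twists. Apply this to the Levi subgroups of $H_w$. By Frobenius reciprocity, there is an integer $C$ such that $l\leq C$ whenever $I_l$ occurs in the parameter of a representation containing one of the $K_H$-types of $x_0$.

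Let $\zeta$ be the central element that acts on the infinitesimal character $(\mu_i)$ by
\[
 \prod_{l=0}^{C}\prod_i\bigl(\mu_i^2-l^2/4\bigr),
\]
and put $x_w=\zeta x_0\neq0$. Suppose that $x_w$ has non-zero image in $\sigma_w$. Then the parameter of $\sigma_w$ has no self-dual irreducible summand. Its component group is trivial, so $\sigma_w$ is generic by (F1).
\end{proof}

\subsection{Proof of Theorem~\ref{start}}

Let $x\in\pi_v$ have non-zero class in $J(\FD)=\Wh(\pi_v|_{H_v})$. Write $\CP=\CP_{\fn_0,\lambda}$ for the Whittaker functional on $[H]$. We must find $x^v\in\pi^v$ with $\CP(x\otimes x^v)\neq0$.

\emph{Step 1: Choose the local vectors.}
Let $S$ be a finite set of places containing $v$, $u$, the archimedean places, and all places where $\pi$, $\psi$ or the datum is ramified. Define a non-zero pure tensor $\varphi_0\in\pi$ as follows.
\begin{itemize}
\item At $v$, take the vector $x'$ attached to $x$ by Lemma~\ref{finite}.
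\item At $u$, take a non-zero vector in the $\sigma_u$-isotypic summand of $\pi_u|_{H_u}$. This summand is non-zero by (C1), since $\sigma_u$ is supercuspidal.
\item At the other finite places of $S$, take any vector provided by Lemma~\ref{finite}.
\item At the real places, take the vectors of Lemma~\ref{real}. At the complex places, take any non-zero vector.
\item Outside $S$, take the spherical vectors.
\end{itemize}

Fix a good place $w_0\notin S$. By strong approximation, the closure of $G(F)G(F_{w_0})$ contains the image of $\mathrm{Spin}(V)(\BA)$, which is the kernel of the spinor norm. The spinor norm is surjective on $H(\BA)$, since $W$ is isotropic. Hence
\[
 G(F)G(F_{w_0})H(\BA)=G(F)H(\BA)G(F_{w_0})
\]
is dense in $G(\BA)$. Some $G(F_{w_0})$-translate of $\varphi_0$ therefore has non-zero restriction to $[H]$. Write this translate as $x'\otimes x_1^v$.

\emph{Step 2: Find a globally generic constituent.}
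The restriction of $x'\otimes x_1^v$ is bounded and is $\sigma_u$-isotypic at $u$. It is thus cuspidal, as in \cite{Pr07}. Let $\sigma$ be a cuspidal representation of $H$ onto which it has non-zero projection. By Lemma~\ref{global} and (F4), every $\sigma_w$ has generic parameter.

For each place $w$, there is an $H_w$-map $\pi_w\to\sigma_w$ that does not kill the chosen vector. It follows that $\sigma_w$ is generic:
\begin{itemize}
\item at $u$, by the choice of $\sigma_u$;
\item at the other finite places of $S$, by Lemma~\ref{finite};
\item at the real places, by Lemma~\ref{real};
\item at the complex places, because the component groups are trivial;
\item at $w_0$, by Lemma~\ref{local}(i);
\item at the remaining places, by (F1), because $\sigma_w$ is spherical.
\end{itemize}
By Lemma~\ref{global}, $\sigma$ is globally generic.

Let $B\colon\pi_v\to\sigma$ send a vector $x''$ to the projection of $(x''\otimes x_1^v)|_{[H]}$. Since $Bx'\neq0$, the class of $Bx$ in $\Wh(\sigma_v)\otimes\sigma^v\simeq\sigma^v$ is non-zero. The functional $\CP$ induces a non-zero functional on the irreducible representation $\sigma^v$. Hence $\CP(h\,Bx)\neq0$ for some $h\in H(\BA^v)$. Put $x_2^v=hx_1^v$ and
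\[
 \Phi=(x\otimes x_2^v)|_{[H]} .
\]
Then $\Phi$ is $\sigma_u$-isotypic at $u$, and its projection $\Phi_\sigma$ satisfies $\CP(\Phi_\sigma)\neq0$.

\emph{Step 3: Separate $\sigma$ from the other constituents.}
Write $\Phi=\sum_{\sigma'}\Phi_{\sigma'}$ for an orthogonal decomposition of the cuspidal spectrum that contains $\sigma$. On functions of a fixed level, $\CP$ is bounded by a Sobolev norm for which the $\sigma'$ are mutually orthogonal. All derivatives of $\Phi$ are bounded. Multiplying the $\Phi_{\sigma'}$ by suitable scalars of absolute value one, we conclude that
\[
 \sum_{\sigma'}|\CP(\Phi_{\sigma'})|<\infty .
\]

Let $\mathcal H$ be the spherical Hecke algebra of $H$ outside a sufficiently large finite set of places containing $S$. For $T\in\mathcal H$, with eigenvalue $\widehat T(\sigma')$ on $\sigma'$, we have
\begin{equation}\label{hecke}
 \CP(x\otimes Tx_2^v)=\sum_{\sigma'}\widehat T(\sigma')\,\CP(\Phi_{\sigma'}).
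\end{equation}
By Lemma~\ref{global}, the $\sigma'$ with $\CP(\Phi_{\sigma'})\neq0$ define distinct points in the compact space of unitary spherical characters of $\mathcal H$. The right side of \eqref{hecke} is therefore the integral of $\widehat T$ against a non-zero finite measure. By the Stone--Weierstrass theorem, it is non-zero for some $T$. Thus $[x]\notin K(\FD)$, and the theorem follows.
\qed

\section{Bessel periods and central values}\label{sec6}

\subsection{Descents with a prescribed local component}

\begin{thm}\label{period}
Let $V$ and $\pi$ be as in Section~\ref{sec5}. Suppose that $G$ is split at $v$ and that the parameter of $\pi_v$ is unramified. Let $\phi_v$ be an irreducible $2r$-dimensional representation of the Weil group of $F_v$, symplectic in case \textup{(O)} and orthogonal in case \textup{(S)}.

There are a Bessel pair $(V,W)$ over $F$ and a cuspidal representation $\tau$ of $\SO(W)$ such that $\tau_v$ has parameter $\phi_v$ and $\Des(\pi)$ is not orthogonal to $\tau$. Here $\dim W=2r+1$ in case \textup{(O)}, and $\dim W=2r$ in case \textup{(S)}.
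\end{thm}

\begin{proof}
Write $n=2s+1$. Start with the datum of Theorem~\ref{start} and apply Theorem~\ref{law}(i) $s$ times. We obtain a datum $\FD$ of type $(s,s+1)$ with $K(\FD)=0$. Its vectors $a,b$ are unchanged modulo $I$. The spaces $W_{\FD_y}$ have the dimension stated in the theorem.

The plane $\langle a,b\rangle$ is hyperbolic over $F_v$ in both cases. Hence $(b+y_0a,b+y_0a)$ runs through all square classes as $y_0$ runs through $F_v$. In case (O), choose $y_0$ so that Lemma~\ref{local}(ii) holds for $\phi_v$ and the pair $(V,W_{\FD_{y_0}})$ with $g=1$. In case (S), choose it so that the discriminant of $W_{\FD_{y_0}}$ corresponds to $\det\phi_v$. In either case, Lemma~\ref{local}(ii) gives a quotient $\tau_v$ of $\Des(\pi_v)$ with parameter $\phi_v$.

By (F2), $\tau_v$ is supercuspidal. Since $\phi_v$ is irreducible, $\tau_v$ is the only member of its packet on this group. By (F1), it is generic for every Whittaker datum. So the $\tau_v$-isotypic summand of $\Des(\pi_v)$ has non-zero Whittaker coinvariants. By \eqref{meaning}, these give a non-zero vector $z\in J(\FD_{y_0})$.

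Apply Theorem~\ref{law}(ii) to $z$, and put $W=W_{\FD_y}$. We obtain $\varphi=x\otimes x^v\in\pi$ with two properties. The image of $x$ in the local descent to $\SO(W)(F_v)$ is isotypic for the conjugate of $\tau_v$ by $\gamma$, and the Whittaker coefficient of $\Des(\varphi)$ is non-zero.

Thus $\Des(\varphi)$ is a non-zero bounded function on $[\SO(W)]$ that is isotypic for a supercuspidal representation at $v$. It is therefore cuspidal. Any cuspidal representation $\tau$ onto which it has non-zero projection has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}

There are infinitely many places $v$ as in the statement. Fix one, and let $\phi_v$ be the parameter of the prescribed supercuspidal representation.

Discard repetitions among the $\Pi_i$. Then add new representations until the total degree is $d(r)$, keeping them all distinct. In case (O), add quadratic characters that are trivial at $v$. In case (S), add cuspidal representations of $\PGL_2(\BA)$ that are unramified at $v$. By (F3), the isobaric sum $\Pi$ of the enlarged list is the lift of a globally generic cuspidal representation $\pi$ of a group $G$ as in Section~\ref{sec5}. This group is split at $v$, and the parameter of $\pi_v$ is unramified.

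Let $\tau$ be given by Theorem~\ref{period}. By (F5), its lift $\Sigma$ is cuspidal, and by (F4), $\Sigma_v$ has parameter $\phi_v$. By (F7),
\[
 \prod_iL(\tfrac12,\Pi_i\times\Sigma)=L(\tfrac12,\Pi\times\Sigma)\neq0 .
\]
Each factor is holomorphic at $s=\frac12$, so each is non-zero there. Since there are infinitely many choices of $\phi_v$, there are infinitely many such $\Sigma$.
\qed

\subsection{Proof of Corollary~\ref{main2}}

Let $n$ now be as in the corollary. If $n=2r+1$, the lifts of $\pi_1$ and $\pi_2$ are sums of orthogonal cuspidal representations, of total degree $2(2r+2)=4r+4$. If $n=2r$, they are sums of symplectic cuspidal representations, of total degree $4r$. Apply Theorem~\ref{main1} to the list of all these summands. By (F3), each resulting $\Sigma$ is the lift of a cuspidal representation $\tau$ of a quasi-split special orthogonal group in $n$ variables.
\qed

\begin{thebibliography}{AGIKMS}

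\bibitem[Ar13]{Ar13} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[At17]{At17} H. Atobe, \emph{On the uniqueness of generic representations in an $L$-packet}, Int. Math. Res. Not. (2017).

\bibitem[AG17]{AG17} H. Atobe and W. T. Gan, \emph{On the local Langlands correspondence and Arthur conjecture for even orthogonal groups}, Represent. Theory 21 (2017).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.

\bibitem[BLM19]{BLM19} V. Blomer, X. Li and S. D. Miller, \emph{A spectral reciprocity formula and non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$}, J. Number Theory 205 (2019).

\bibitem[BH03]{BH03} C. J. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).

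\bibitem[CS80]{CS80} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).

\bibitem[Ch]{Ch} C. Chen, \emph{The local Gan--Gross--Prasad conjecture for special orthogonal groups over Archimedean fields}, preprint.

\bibitem[CL]{CL} C. Chen and Z. Luo, \emph{The local Gross--Prasad conjecture over $\BR$: epsilon dichotomy}, preprint, 2022.

\bibitem[FH95]{FH95} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem[GGP12]{GGP12} W. T. Gan, B. H. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GJR04]{GJR04} D. Ginzburg, D. Jiang and S. Rallis, \emph{On the nonvanishing of the central value of the Rankin--Selberg $L$-functions}, J. Amer. Math. Soc. 17 (2004).

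\bibitem[GRS03]{GRS03} D. Ginzburg, S. Rallis and D. Soudry, \emph{On Fourier coefficients of automorphic forms of symplectic groups}, Manuscripta Math. 111 (2003).

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[JN]{JN} S. Jana and R. Nunes, \emph{Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, preprint, 2021.

\bibitem[JZ20a]{JZ20a} D. Jiang and L. Zhang, \emph{Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020).

\bibitem[JZ20b]{JZ20b} D. Jiang and L. Zhang, \emph{On the non-vanishing of the central value of certain $L$-functions: unitary groups}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Ka13]{Ka13} T. Kaletha, \emph{Genericity and contragredience in the local Langlands correspondence}, Algebra Number Theory 7 (2013).

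\bibitem[Luo05]{Luo05} W. Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\BA_{\mathbb Q})$}, Duke Math. J. 128 (2005).

\bibitem[M\oe09]{Moe09} C. M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[MW12]{MW12} C. M\oe glin and J.-L. Waldspurger, \emph{La conjecture locale de Gross--Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012).

\bibitem[NV21]{NV21} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[Pr07]{Pr07} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).

\bibitem[RY]{RY} M. Radziwi{\l}{\l} and L. Yang, \emph{Non-vanishing of twists of $\GL_4(\BA_{\mathbb Q})$ $L$-functions}, preprint, 2023.

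\bibitem[SS13]{SS13} A. Saha and R. Schmidt, \emph{Yoshida lifts and simultaneous non-vanishing of dihedral twists of modular $L$-functions}, J. Lond. Math. Soc. 88 (2013).

\bibitem[Wa91]{Wa91} J.-L. Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[Wang]{Wang} Z. Wang, \emph{Rational wavefront sets and the descent method for finite classical groups}, arXiv:2606.09230.

\bibitem[Xu17]{Xu17} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\SO(N)$}, Manuscripta Math. 154 (2017).

\bibitem[Zh14]{Zh14} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).

\end{thebibliography}

\end{document}
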